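\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{process}{The Seeded Process}
\newtheorem*{explore}{The Exploration}

\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{The critical window for $K_r$-bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $K_r$-bootstrap percolation, an edge of $K_n$ becomes infected when all other edges of some copy of $K_r$ containing it are infected. Balogh, Bollob\'as and Morris located the critical probability of this process up to a poly-logarithmic factor. For $r \ge 5$, Bartha, Kolesnik, Kronenberg and Peled showed that it is asymptotic to $(\gamma n)^{-1/\lambda}$, for explicit $\gamma$ and $\lambda$. We determine the width of the critical window, for every $r \ge 5$, up to a poly-logarithmic factor. The width is $n^{-1-1/(2\lambda)}$, the least that any property with this threshold can have. We also obtain a power-saving error term for the critical probability.
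\end{abstract}

\maketitle

\section{Introduction}

A bootstrap process is a cellular automaton in which an infected set grows according to a local rule. When the initial set is random, one asks at which density it begins to infect everything, and how abruptly this happens. We shall study these questions for a process on the edges of the complete graph, which Bollob\'as~\cite{Bol} introduced in his work on weak saturation.

Start with a graph $G \subset K_n$ of infected edges, and repeatedly infect any edge which is the only uninfected edge of a copy of $K_r$. Write $\< G \>$ for the final graph, and say that $G$ \emph{percolates} if $\< G \> = K_n$. The \emph{critical probability} $p_c = p_c(n,K_r)$ is the value of $p$ at which $G_{n,p}$ percolates with probability $1/2$. Set
$$k := \binom r2 - 1, \qquad \lambda := \frac{k-1}{r-2}, \qquad \gamma := \left( \frac{k^k}{(k-1)^{k-1}(r-2)!} \right)^{1/(r-2)}.$$

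For $r = 3$ percolation is connectivity. Balogh, Bollob\'as and Morris~\cite{BBM} proved that, for every $r \ge 4$, the critical probability is within a factor $O(\log n)$ of $n^{-1/\lambda}$. Work of Angel and Kolesnik~\cite{AK1,AK2,Kol} gives $p_c(n,K_4) \sim (3n\log n)^{-1/2}$. For $r \ge 5$, Bartha and Kolesnik~\cite{BK} removed the logarithm from the upper bound, and Bartha, Kolesnik, Kronenberg and Peled~\cite{BKKP} proved that there is a sharp threshold at
$$p_* := (\gamma n)^{-1/\lambda}.$$
That is, $p_c = (1+o(1))p_*$, and the transition takes place in a window of width $o(p_*)$. For the process with $K_r$ replaced by an arbitrary graph, see~\cite{KMN}.

Our main result determines the width of the window up to a poly-logarithmic factor.

\begin{thm}\label{thm:window}
For every $r \ge 5$ there is a constant $C$ such that, as $n \to \infty$,
$$\Pr\big( G_{n,p} \textup{ percolates} \big) \to
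\begin{cases}
0 & \text{if } p \le p_c - n^{-1-1/(2\lambda)} (\log n)^C,\\
1/2 & \text{if } p = p_c + o\big( n^{-1-1/(2\lambda)} \big),\\
1 & \text{if } p \ge p_c + n^{-1-1/(2\lambda)} (\log n)^C.
\end{cases}$$
\end{thm}

The middle line is a general fact about random graphs, and shows that the other two are optimal apart from the logarithms. For example, if $r = 5$ then $p_c$ has order $n^{-3/8}$ and the window has width $n^{-19/16+o(1)}$. Along the way we improve the estimate of~\cite{BKKP} for the position of the window.

\begin{thm}\label{thm:pc}
For every $r \ge 5$ there is a constant $c > 0$ such that
$$p_c(n,K_r) = \big( 1 + O(n^{-c}) \big) (\gamma n)^{-1/\lambda}.$$
\end{thm}

The arguments of~\cite{BBM,BKKP} count the `witness graphs' responsible for the infection of an edge. Close to $p_c$ these graphs are too large for us to count, and we prove Theorem~\ref{thm:window} without computing $p_c$ to the same accuracy. We show that every long chain of infections passes through a copy of $K_r$ whose initial edges have had no other effect. This copy can be resampled, which moves the edge that it infects to a random position. It follows that any one edge is worth no more than poly-logarithmically many uniformly random edges, and a martingale argument then gives concentration.

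In Section~\ref{sec:cascades} we prove the combinatorial results that we need, and in Section~\ref{sec:local} we use them to describe the process near the threshold. We prove Theorem~\ref{thm:pc} in Section~\ref{sec:super} and Theorem~\ref{thm:window} in Section~\ref{sec:conc}. Section~\ref{sec:open} contains some open problems.

Throughout, $r \ge 5$ is fixed and $n$ is large. Implied constants, and positive constants $c$ and $C$, depend only on $r$. We use four standard facts about product measures; see~\cite{Gri,JLR}.
\begin{itemize}
\item Increasing events are positively correlated (Harris).
\item The probability that several increasing events hold with disjoint certificates is at most the product of their probabilities (the BK inequality).
\item The derivative in $p$ of the probability of an increasing event is the expected number of pivotal edges (Russo).
\item Let $X$ count the members of a set system contained in a random set, and let $\overline\Delta$ be the expected number of ordered intersecting pairs of these, equal pairs included. Then $\Pr(X \le \Ex X/2) \le \exp( - (\Ex X)^2 / (8\overline\Delta) )$ (Janson).
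\end{itemize}

\section{Cascades of cliques}\label{sec:cascades}

In this section we show that a sequence of infections which uses few initial edges is close to a tree, and we count such sequences. This principle, and the division of steps into three kinds, are due to Bartha, Kolesnik, Kronenberg and Peled~\cite{BKKP}, who built on the Red Edge Algorithm of~\cite{BBM} and on~\cite{BK}. We need to allow several target edges and several kinds of initial edge, so we give full proofs.

An \emph{edge} is any pair of vertices, and a \emph{clique} is an $r$-set, which we identify with its $k+1$ edges. Since $r \ge 5$, we have $\lambda \ge r/2 + 1/6$, and hence
\begin{equation}\label{eq:bal}
\binom i2 - 1 \le \Big( \lambda - \frac16 \Big)(i-2) \qquad \text{for } 2 \le i \le r-1.
\end{equation}

A \emph{listing} of a family of cliques consists of an edge, the \emph{root}, and an ordering in which each clique contains the root or an edge of an earlier clique. The family is \emph{connected} if it has a listing. A vertex of a clique is \emph{old} if it lies in the root or in an earlier clique. A clique with exactly two old vertices is \emph{regular}; it is \emph{attached} at the edge joining them, and \emph{introduces} its other $k$ edges. The \emph{defect} of a connected family of $a$ cliques on $v$ vertices is
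$$d := 2 + (r-2)a - v = \sum_K \big( \#\{\text{old vertices of } K\} - 2 \big).$$
Thus every listing has between $d/(r-2)$ and $d$ irregular cliques, and every connected subfamily has defect at most $d$.

A connected family of defect zero is a \emph{tree}. The following facts about a tree are immediate by induction. Two cliques share at most two vertices, every complete subgraph lies in one of the cliques, and non-adjacent vertices are not joined by three internally disjoint paths. In particular,
\begin{equation}\label{eq:closed}
\text{an $r$-set which spans at least $k$ edges of a tree is one of its cliques.}
\end{equation}

\begin{defn}
A \emph{cascade} is a sequence of distinct cliques, each of which may have one distinguished edge, its \emph{output}, lying in no earlier clique. The other edges of a clique are its \emph{inputs}. Edges of the cascade which are not outputs are \emph{leaves}. The \emph{excess} of a connected cascade on $v$ vertices is
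$$x := \#\{\text{leaves}\} - 1 - \lambda(v-2).$$
\end{defn}

To \emph{concatenate} cascades, write them one after another, omit repeated cliques, and cancel outputs which now lie in an earlier clique. This creates no new leaves.

\subsection{Extremal results}

Call a set $Y$ of vertices of a tree \emph{convex} if no vertex outside $Y$ has three neighbours in $Y$, and any two vertices of $Y$ which are joined by a path of length at most $4$ with interior outside $Y$ are adjacent. The empty set and single edges are convex, and convexity passes to subtrees.

\begin{lemma}\label{lem:hull}
Every set $X$ of vertices of a tree lies in a convex set of size $O(|X|)$.
\end{lemma}

\begin{proof}
Start with $Y_1 = X$. While two non-adjacent vertices of $Y_1$ are joined by a path of length at most $6$ with interior outside $Y_1$, add this path to $Y_1$. Consider the number of blocks plus seven times the number of components of the graph induced on $Y_1$. This decreases if the path joins two components. It also decreases otherwise: the ends lie in no common block, as there would then be three internally disjoint paths between them, so at least two blocks merge. Further induced edges do not increase it. Hence we stop with $|Y_1| = O(|X|)$.

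Obtain $Y$ by adding the cliques with at least three vertices in $Y_1$. There are at most $|Y_1|$ of them, since each has a vertex of $Y_1$ which is not old. Let $K$ be one, let $y \in K \setminus Y_1$, and let $y' \in Y$ be joined to $y$ by a path of length at most $4$ with interior outside $Y$. We claim that $y' \in K$. If $y' \in Y_1$, then extending the path shows that $y'$ is equal or adjacent to each vertex of $K \cap Y_1$, so $y' \in K$. Otherwise $y'$ lies in an added clique $K'$; the same argument applies to each vertex of $K' \cap Y_1$, and so $K' = K$.

The condition on paths follows. If $z \notin Y$ had three neighbours in $Y$, they would lie in a clique with $z$, and either all in $Y_1$ or all in one added clique. In both cases $z$ would have been added.
\end{proof}

\begin{lemma}\label{lem:structure}
The excess $x$ of a connected cascade is a non-negative multiple of $1/(r-2)$. Its cliques can be divided into \emph{outer} and \emph{inner} cliques so that the following hold.
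\begin{itemize}
\item[$(a)$] The first clique containing a given vertex or leaf is outer, and at most $x$ outer cliques have no output.
\item[$(b)$] If there are $a_o$ outer cliques, then $d_o := 2 + (r-2)a_o - v$ satisfies $0 \le d_o \le 2rx$.
\item[$(c)$] Some set $Y$ of $O(x)$ vertices contains all the inner cliques, and contains the outputs of only $O(x)$ outer cliques.
\item[$(d)$] The defect is $O(x^r)$, and every listing has $O(x)$ irregular outer cliques.
\end{itemize}
In particular, if $x = 0$ then the cascade is a tree and every clique has an output.
\end{lemma}

\begin{proof}
Add the cliques in order. The \emph{parts} of a new clique $K$ are the connected components of the earlier cliques which share an edge with $K$, together with the new leaves of $K$. We regard a new leaf as a component with two vertices and $x = d_o = 0$. Call $K$ inner if it has only one part. An inner clique adds no vertex or leaf, and so changes neither $x$ nor $d_o$.

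Suppose that $K$ has parts $\cC_1,\dots,\cC_j$, where $j \ge 2$, and that $\cC_i$ contains $s_i$ vertices and $k_i$ edges of $K$. Let $\iota = 1$ if $K$ has no output, and $\iota = 0$ otherwise, so that $\sum k_i = k + \iota$. The merged component has $r + \sum (v(\cC_i) - s_i) - w$ vertices, for some $w \ge 0$. Its values of $d_o$ and $x$ exceed the sums of those of the parts by
$$\delta := w + \sum_i (s_i - 2) \qquad \text{and} \qquad \iota + \lambda w + \sum_i \big( \lambda(s_i - 2) + 1 - k_i \big),$$
respectively. In the last sum, a term with $s_i < r$ is at least $(s_i-2)/6$, by~\eqref{eq:bal}. A term with $s_i = r$ equals $k - k_i$; this is at least $1$, except that one such term may vanish when $\iota = 1$. Hence $x$ increases by at least $\max\{\iota, \delta/(2r)\}$, which proves $(a)$ and $(b)$. Call $K$ \emph{costly} if $\delta > 0$. There are $O(x)$ costly cliques and, by~\eqref{eq:closed}, a component which contains an inner clique also contains a costly one.

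To prove $(c)$, we unfold the cascade. Take disjoint copies of the outer cliques. When an outer clique $K$ is added, choose an edge $g_i$ of $K$ in each part $\cC_i$ which is not a new leaf. If $g_i$ lies in an outer clique of $\cC_i$, glue the copy of $K$ to the copy of one such clique along $g_i$. Otherwise call the copy of $g_i$ in $K$ \emph{loose}. We obtain a disjoint union $T$ of trees, with a projection $\pi$ to the cascade. For a component $\cC$ arising at any stage, let $T_\cC$ be the union of the copies of its outer cliques.

When $K$ is costly, \emph{mark} the vertices of its copy. Also, for each vertex of $\cC_i$ which lies in $K$ or in another part, mark one preimage in $T_{\cC_i}$. This makes $O(\delta)$ marks, and so $O(x)$ in all.

Consider the sum of $(b-1)_+$ over the trees built so far, where $b$ is the number of loose edges in the tree. If $j'$ of the parts of $K$ contain costly cliques, then adding $K$ increases this sum by at most $(j'-1)_+$. These increments total at most the number of costly cliques. Call a tree of $T$ \emph{busy} if it has a marked vertex or two loose edges; we have shown that the busy trees contain $O(x)$ loose edges. In each busy tree, apply Lemma~\ref{lem:hull} to the marked vertices and the ends of loose edges. Let $Y^*$ be the union of the resulting sets, so $|Y^*| = O(x)$, and put $Y = \pi(Y^*)$.

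Let $Y_\cC$ consist of the vertices of $Y^*$ in $T_\cC$ and the ends of the loose edges created in $\cC$. This set is convex in each tree of $T_\cC$. We claim that
\begin{itemize}
\item[(i)] distinct vertices of $T_\cC$ with the same image both lie in $Y_\cC$;
\item[(ii)] the inner cliques of $\cC$ lie in $\pi(Y_\cC)$, and $\pi(Y_\cC) \subset Y$.
\end{itemize}
We use induction. Suppose first that an outer clique $K$ is added. A new loose edge projects into an inner clique of the corresponding part, so (ii) persists. If $K$ is costly then (i) persists by the marking. If not, then $\cC_i$ meets $K$ and the other parts only in $g_i$. This edge is either glued, or else its ends have all their preimages in $T_{\cC_i}$ and in the copy of $K$ inside $Y_\cC$. Again (i) persists.

Suppose next that an inner clique $K$ is added to $\cC$, and that $Z = K \setminus \pi(Y_\cC)$ is non-empty. The vertices of $Z$ have unique preimages, and the inputs of $K$ which meet $Z$ are images of edges of $T_\cC$. By convexity, each $z \in Z$ sends at most two inputs to $K \setminus Z$, and hence at least one to $Z$. So $|Z| \ge 2$, and the inputs inside $Z$ form a graph of diameter at most $2$. By convexity again, the neighbours of $Z$ in $Y_\cC$ are pairwise adjacent, and so have distinct images. Thus $K$ lifts to an $r$-set spanning at least $k$ edges of $T_\cC$. By~\eqref{eq:closed} it repeats an earlier clique, a contradiction. This proves the claim.

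If the output of an outer clique lies in $Y$ then, by (i), its copy has both ends in the final set $Y_\cC$. It is not loose, so it is one of the at most $r|Y^*|$ edges spanned by $Y^*$. This proves $(c)$, and the bound on the defect follows. Finally, in any listing at most $|Y|$ vertices first appear in inner cliques, so at most $d_o + |Y|$ outer cliques are irregular.
\end{proof}

\subsection{Counting cascades}

A \emph{witness tree} for an edge $e$ is either $e$ itself, as a single leaf, or a tree formed by attaching witness trees at the $k$ inputs of a clique with output $e$. Put $\nu = n^{r-2}/(r-2)!$ and $q_* = kp_*/(k-1)$. The function $q - \nu q^k$ attains its maximum $p_*$ at $q_*$, and
\begin{equation}\label{eq:crit}
k \nu q_*^{k-1} = 1.
\end{equation}
For $p \le p_*$, induction on depth shows that the expected number of witness trees for $e$ with leaves in $G_{n,p}$ is at most the least positive root $q(p) \le q_*$ of $q = p + \nu q^k$.

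A \emph{diagram} is a connected cascade with a non-empty connected subfamily, its \emph{top}, such that the output of each clique outside the top lies in another clique. A \emph{sink} is a top clique with an output which lies in no other top clique. Some leaves lying in top cliques may be declared \emph{special}, and given one of four labels. The \emph{support} of a diagram is its set of leaves, with these labels. Note that the support determines the vertex set.

\begin{lemma}\label{lem:count}
Let $s \ge 1$ and $2 \le L \le m^r$. Consider the diagrams in $K_n$ with excess $x$, at most $m$ vertices, at most $L$ top cliques, and at most $s$ sinks and special leaves in total. Summing over their supports, we have
$$\sum p_*^{\#\{\textup{leaves}\}} \le n^2 p_*^{1+x} L^{O(s)} m^{O(x)}.$$
\end{lemma}

\begin{proof}
We may assume that $s \le 2kL$ and $x \le m^2$. Take disjoint copies of the outer cliques. Whenever possible, glue the copy of $K$ along its output to the copy of another outer clique containing that edge, which must be a top clique if $K$ is. This gives a forest $F$ of $u$ rooted trees. By Lemma~\ref{lem:structure} we have $u \le s + O(x)$, and the number $u_t$ of top cliques among the roots is $u - O(x)$.

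Order the vertices of $F$ with those of top cliques first, and call a vertex a \emph{repeat} if its image has already occurred. There are $2u - 2 + d_o$ repeats. If $a_t$ of the outer cliques are in the top, then their copies have $2u_t + (r-2)a_t$ vertices. Since the top is connected, these have at most $2 + (r-2)a_t + |Y|$ images. So only $O(x)$ repeats lie outside the top. It follows also that $O(s+x)$ edges of $F$ project into $Y$, and only $O(x)$ of them lie outside the top.

Order the $r-2$ vertices of each outer clique outside its output, choosing a nominal output if it has none. Then $F$ becomes a forest of plane $k$-ary trees. The support is determined by this forest, the images of the $v$ vertices which are not repeats, and a list of pointers into $F$. The pointers give each repeat and the vertex which it repeats, the nominal outputs, the edges which project to outputs of inner cliques, and the special leaves with their labels. There are $O(s+x)$ pointers to cliques of depth less than $L$, and $O(x)$ others, for which there are $m^{O(x)}$ choices.

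Each support has at least $(r-2)!^{a_o}$ descriptions. With $z = \nu p_*^{k-1}$, we have
$$\frac{n^v p_*^{\#\{\text{leaves}\}}}{(r-2)!^{a_o}} = n^2 p_*^{1+x} \gamma^{d_o} z^{a_o}.$$
The sum of $z^{|T|}$ over plane $k$-ary trees $T$, including the empty tree, is $y = k/(k-1)$. By~\eqref{eq:crit}, $z^{|T|}/y$ is the law of a critical Galton--Watson tree. Given the paths to $i$ pointers of depth less than $L$ in a forest of $u$ such trees, the expected number of choices for the next is $O((u+i)L^2)$. Hence the forests with their pointers have total weight at most
$$y^{s + O(x)} \big( C(s+x)L^2 \big)^{O(s+x)} m^{O(x)} \le L^{O(s)} m^{O(x)},$$
as required.
\end{proof}

\section{The local structure of the process}\label{sec:local}

In this section we start from a slightly subcritical random graph, add further edges, and describe the process until the number of infected edges has grown by a small proportion. The outcome is Proposition~\ref{prop:local}.

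Choose constants $\ell$, $d_0$, $C_0$ and $1/c_0$ in this order, each sufficiently large in terms of $r$ and the earlier ones. Let $\omega$ be an integer with $(\log n)^2 \le \omega \le n^{c_0}$, and set
\begin{gather*}
\eta = \omega^{-2k}, \qquad L_0 = \omega^3 \eta^{-k\ell}, \qquad L_1 = \omega^4 L_0^2, \qquad L = L_1^{3r},\\
\zeta = L^{-C_0}, \qquad \eps = \zeta^4, \qquad m = \omega/\eps.
\end{gather*}
These are fixed powers of $\omega$, and $c_0$ is so small that factors $\omega^{O(1)}$ are negligible beside the fixed powers of $n$ below. Put $N = n^2p_*$, $M = \lceil \zeta N \rceil$ and $\rho = \eta p_*$. An event is \emph{very likely} if it has probability $1 - O(n^{-4k})$.

Let $p_*/2 \le p_0 \le (1-\eps)p_*$, let $G_0 = G_{n,p_0}$, and put $A_0 = \< G_0 \>$. Place each edge of $G_0$ independently in a set $H$ of \emph{hidden} edges with probability $\rho/p_0$. Let $u_1,u_2,\dots$ be independent uniformly random edges, and write $U_t = \{u_1,\dots,u_t\}$. Fix $t \le 3M$ and a set $B$ of at most $k$ edges. The \emph{seeds} are $u_1,\dots,u_t$, followed by the edges of $B$.

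A clique is \emph{dense} in a graph if at least $k$ of its edges lie in that graph, by default the infected graph. It is \emph{available} if exactly $k$ of its edges are infected. To \emph{use} it is to infect its last edge; this edge is its output, and the clique is the \emph{parent} of the edge. Fix an order on the cliques.

\begin{process}
Pass from $G_0$ to $A_0$, always using the first available clique. Then perform \emph{steps} as follows, stopping after $3M$ steps or when none is possible.
\begin{enumerate}
\item[1.] If an available clique contains the edge infected at the previous step, use the first such clique.
\item[2.] Otherwise use the first available clique.
\item[3.] If there is none, examine the remaining seeds in order until an uninfected one is found, and infect it.
\end{enumerate}
The edges infected and the cliques used in these steps are called \emph{late}.
\end{process}

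A \emph{move} from an edge $f$ is a pair $(K,e)$ such that $e$ and $f$ are disjoint edges of the clique $K$. The other $k-1$ edges of $K$ are its \emph{side edges}.

\begin{defn}
A step which uses $K$ to infect $e$ is \emph{quiet} if $(K,e)$ is a move from the edge $f$ infected at the previous step and, just before the step,
\begin{itemize}
\item $K$ is the only available clique containing $f$, and
\item the side edges are hidden, lie in no other dense clique, and have not been examined as seeds.
\end{itemize}
The edge $e$ is a \emph{head} if this step and the $\ell-1$ before it are quiet, and none of those $\ell-1$ infected a head. The cliques of these $\ell$ steps form the \emph{link} of $e$.
\end{defn}

Distinct links have no clique in common, and distinct quiet steps have no side edge in common. The next observation follows by induction on time.

\begin{obs}\label{obs:delete}
Let $A$ be the infected graph just before step $i$. Suppose that no edge of $S$ lies in a clique dense in $A \cup S$, or is examined as a seed in the first $i$ steps. Delete $S$ from $H$ and $G_0$ (if $S \subset H$), or add it to both (if $S \cap A = \emptyset$). This changes neither the dense cliques at any time before step $i$, nor the first $i$ steps, nor which of them are quiet.
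\end{obs}

In particular, this applies to the side edges of step $i+1$ if that step is quiet.

Join two late cliques if they have a common input, or if the output of one is an input of the other and is not a head. The resulting components are the \emph{clusters}. A move $(K,e)$ from $f$ is \emph{vacant} for a graph $A$ if no edge of $K$ other than $f$ lies in $A$, or in another clique which is dense in $A \cup K$. For a set $X$ of edges, let $\cN(A,X)$ be the family of non-empty edge sets $S$ such that $S \subset Q \subset S \cup A \cup X$ for some copy $Q$ of $K_r^-$ containing an edge of $X$. Here $K_r^-$ is $K_r$ minus an edge.

\begin{prop}\label{prop:local}
With probability $1 - O(n^{r-4k})$, the following hold for the final infected graph $A$ of the Seeded Process.
\begin{itemize}
\item[$(a)$] Every cluster has at most $L_1$ cliques.
\item[$(b)$] For every edge $f$, a proportion at least $\omega^{-k}$ of the moves from $f$ are vacant.
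\item[$(c)$] If $|X| \le \omega$, then $\sum_{S \in \cN(A,X)} (2\rho)^{|S|} \le 1/10$.
\end{itemize}
\end{prop}

The idea is that heads behave like a very sparse random set of edges. We therefore never need to follow the history of an edge beyond a head.

\subsection{Witnesses and patterns}

We begin with $A_0$, using the argument of Aizenman and Lebowitz~\cite{AL} as in~\cite{BBM}. A \emph{$B$-witness} is a connected cascade with leaves in $G_0 \cup B$, in which every output, with at most one exception, lies in a later clique.

\begin{lemma}\label{lem:early}
It is very likely that the following hold for every set $B$ of at most $k$ edges.
\begin{itemize}
\item[$(a)$] No $B$-witness has more than $m$ and at most $km$ vertices.
\item[$(b)$] The $B$-witnesses with at most $m$ vertices which contain an edge of $B$ cover $\omega^{O(1)}$ edges.
\item[$(c)$] $|\< G_0 \cup B \> \setminus A_0| \le \omega^{O(1)}$.
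\end{itemize}
Moreover, $|A_0| \le n^{2-c}$ with high probability.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:count} with all cliques in the top, and with the leaves in $B$ special. The probability that $(a)$ fails is at most $n^{O(1)}(1-\eps)^m \le n^{O(1)}e^{-\omega}$. For $(b)$, let $Z$ count the edges covered by those witnesses which contain a given $b \in B$. Concatenating $\omega$ of them gives a diagram with at most $\omega$ sinks, so $\Ex Z^\omega \le n^{O(1)} (\omega m)^{O(\omega)}$, and Markov's inequality applies.

Now run the process from $G_0 \cup B$. To each newly infected edge assign its parent, together with the cliques assigned to the inputs of the parent. This is a $B$-witness. The largest number of vertices in such a witness grows by a factor of at most $k$ with each infection, so by $(a)$ it never exceeds $m$. Hence $(c)$ follows from $(b)$. Taking $B = \emptyset$, Lemma~\ref{lem:count} also gives $\Ex|A_0| \le \omega^{O(1)}N$.
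\end{proof}

Consider any time after $A_0$ is reached, and let $A$ be the infected graph. The \emph{trace} of $e \in A$ is empty if $e$ is a head or has no parent. Otherwise it consists of the parent of $e$ and the traces of its inputs. The late cliques of a trace lie in one cluster.

A \emph{pattern} is a connected family of cliques, with some edges outside $A$ declared \emph{ghost} and at most $k+1$ others declared \emph{free}, subject to two conditions. First, the ghost edges must lie in an auxiliary random graph $G' = G_{n,\omega p_*}$, independent of everything else. Second, the cliques of the family which have not been used must be ordered so that each has at most one edge which is not in $A$, not ghost or free, and not in an earlier one. Such an edge is its output.

The \emph{diagram of a pattern} is obtained by adding the traces of all its edges in $A$. The used cliques come first, in order of use, and then the others. The top consists of the pattern and the late cliques. Each leaf is ghost, free, in $G_0$, or late, and a late leaf is a seed or a head. The \emph{complexity} of the pattern is the number of sinks plus the number of ghost edges. Put $s_0 = 10k(d_0+1)$.

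\begin{lemma}\label{lem:pattern}
Consider, at all times, the patterns whose diagram has at most $L$ top cliques, and whose complexity is at most $s_0(h+1)$, where $h$ is the number of late leaves. It is very likely that all these diagrams have $h < \omega$ and defect at most $d_0$. If $B = \emptyset$ then, with high probability, those with one free edge and positive defect cover at most $n^{2-c}$ edges.
\end{lemma}

\begin{proof}
Let $\cD$ be such a diagram. By Lemma~\ref{lem:early} we may assume that it has $\omega^{O(1)}$ vertices. For each leaf which is a head, move backwards along its link, adding cliques to the top for as long as they are not in $\cD$ but have a side edge in $\cD$. If we stop at a clique with no side edge in $\cD$, call its output a \emph{fresh} leaf. If we add the whole link and thereby create a new late leaf, declare that leaf free. Declare also the leaves which are seeds from $B$ to be free.

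Let $x$ be the excess of the enlarged diagram. The added cliques are outer, by Lemma~\ref{lem:structure}$(a)$, and they are irregular when listed after $\cD$. So there are $O(x)$ of them, with a constant independent of $\ell$, and at most $x/4$ whole links were added. Thus there are at most $\varphi + x/4$ free leaves, where $\varphi \le 2k+1$ counts $B$ and the free edges of the pattern. Also $h \le h' + O(x+1)$, where $h'$ counts the leaves which are fresh or are random seeds.

Let $F_0$ be a set of edges. Consider the event that $F_0 \subset G_0$, that some given edges are random seeds, and that $e_1,\dots,e_j$ are infected in this order by quiet steps with no side edge in $F_0$. Delete the side edges of the last of these steps, which is a move from some edge $f$. By Observation~\ref{obs:delete}, we obtain an outcome in the corresponding event for $e_1,\dots,e_{j-1}$, in which $f$ is one of at most $3M$ late edges. So passing from $j-1$ to $j$ multiplies the probability by at most
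$$3M n^{r-4} (2\rho)^{k-1} = O(\zeta p_*).$$
It follows that a given support, with $g$ ghost leaves, occurs with probability at most
$$h'! \, (C\zeta)^{h'} \omega^g \, p_*^{\#\{\text{leaves}\} - \varphi - x/4}.$$
There are $O(s_0(h'+x+1))$ sinks and special leaves. By Lemma~\ref{lem:count}, the expected number of supports which occur, for given $h'$ and $x$, is at most
$$\omega^{O(1)} n^2 p_*^{1-\varphi} \big( L^{O(s_0)} \zeta \big)^{h'} \big( \omega^{O(1)} p_*^{3/4} \big)^x \le \omega^{O(1)} n^2 p_*^{1-\varphi} \, 2^{-h'} p_*^{x/2},$$
by the choice of $C_0$ and $c_0$. So it is very likely that always $h' \le \omega/2$ and $x \le x_0$, where $x_0$ does not depend on $s_0$. Lemma~\ref{lem:structure}$(d)$ now gives the first assertion. For the second, take $\varphi = 1$ and sum over $x > 0$.
\end{proof}

\begin{lemma}\label{lem:union}
Assume the first conclusion of Lemma~\ref{lem:pattern}. Suppose that some patterns have an edge in common, and that the union of any $i$ of them is a pattern of complexity at most $(k+2)i$. If the diagram of the union of all of them has at most $L$ top cliques, then it has fewer than $\omega$ late leaves and defect at most $rd_0$.
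\end{lemma}

\begin{proof}
Any $\omega$ late leaves would already be late leaves for a union of at most $\omega$ patterns, contrary to Lemma~\ref{lem:pattern}. Now list the diagrams of the patterns one after another, each from the common edge, omitting repetitions. If the defect exceeds $rd_0$, there are $d_0+1$ irregular cliques. For each of them keep the pattern in whose diagram it first appears, and one which supplies a third old vertex. The union of these at most $2(d_0+1)$ patterns has a diagram of defect greater than $d_0$, again a contradiction.
\end{proof}

Fix a listing of the diagram of a pattern. The edges introduced by a regular clique are \emph{children} of the edge at which it is attached. An edge is \emph{exceptional} if it is a late leaf or lies in an irregular clique. It is \emph{good} if neither it nor any of its descendants is exceptional.

\begin{obs}\label{obs:good}
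Let $g \in A$ be good, and introduced by a regular clique other than its parent. Then $g \in A_0$, and its trace is a witness tree made of $g$ and descendants of $g$.
\end{obs}

\begin{proof}
If $g$ is a leaf then $g \in G_0$. Otherwise its parent is in the diagram, is regular, and is attached at $g$. Apply induction to the inputs of the parent.
\end{proof}

If no edge of a set descends from another, then the number of edges in the set which are not good is at most the number of exceptional edges. We shall use this repeatedly.

\subsection{Finding quiet steps}

A \emph{clean tree} is a tree, with a root edge, made up of \emph{main} cliques and traces. Each main clique is attached at the root or at the output of another main clique, and has an output of its own. Its other $k-1$ edges, the \emph{side edges}, lie in $A_0$, and their traces are witness trees attached at them. We require either that the main cliques are late, with their actual outputs, or that neither the root nor their outputs lie in $A$. If the main cliques form a path, we have a \emph{clean path}. A main clique is \emph{plain} if it is a move from the edge at which it is attached, and its side edges are hidden.

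Call a time \emph{tame} if no cluster has more than $kL_1+1$ cliques. At such a time, the diagram of a pattern with at most $L_1^{2r}$ cliques has at most $L$ top cliques.

\begin{lemma}\label{lem:quiet}
It is very likely that the following hold at every tame time.
\begin{itemize}
\item[$(a)$] Every clean path with $L_0$ main cliques has $\ell$ consecutive plain cliques, not including the first clique, none of whose inputs is a seed or lies in a dense clique outside the clean path.
\item[$(b)$] Every clean tree whose main cliques have depth at most $L_0$ has $O(\omega L_0^2)$ main cliques.
\item[$(c)$] For every $f$, if $G'$ contains the side edges of $\omega^2$ moves from $f$ which pairwise meet only in $f$, then it contains the side edges of a vacant move from $f$.
\item[$(d)$] Every set $W$ of at least two vertices lies in at most $2\omega^k$ cliques in which all but at most one of the edges not inside $W$ belong to $A \cup G'$.
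\end{itemize}
\end{lemma}

\begin{proof}
A \emph{twig} at an edge $b$ is a tree consisting of a clique containing $b$ and witness trees, with leaves in $G_0$, attached at $k-1$ of its other edges. By~\eqref{eq:crit}, the expected number of twigs at $b$ is at most $1$. By Harris's inequality, a given set of at most $k\ell$ edges carries no twig with probability at least $\kappa = e^{-2k\ell}$. Given $\omega^2$ such sets, the BK inequality bounds the probability that all but $C\omega$ of them carry twigs with disjoint sets of leaves by
\begin{equation}\label{eq:twigs}
\binom{\omega^2}{C\omega}(1-\kappa)^{\omega^2 - C\omega} \le e^{-\omega}.
\end{equation}

For $(a)$, we sum over possible clean paths, recording which leaves are hidden. Each main clique, with its witness trees, contributes to the expected number a factor of at most $\theta = \binom{r-2}{2}\nu\rho^{k-1} \ge \eta^k$ if it is plain, and at most $1 - \theta$ if not. Divide the main cliques after the first into blocks of length $\ell$. By Chernoff's bound, the expected number of paths with fewer than $\omega^2$ blocks of plain cliques is at most $n^2e^{-\omega}$. In every other path select $\omega^2$ such blocks. Given the leaves of the path, the probability that more than $\omega$ of these blocks have a seed as an input is at most $e^{-\omega}$. Also~\eqref{eq:twigs} applies to the sets of inputs of the blocks, for twigs whose leaves avoid the path. So it is very likely that no path has any of these three faults.

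Suppose that $(a)$ nevertheless fails. Then at least $\omega^2 - \omega$ selected blocks have an input $b_i$ in a dense clique $K_i'$ outside the path. Apply Lemma~\ref{lem:union} to the patterns formed by the main cliques and one $K_i'$, with the root free if it is not in $A$. List the diagram of their union with the clean path first and the $K_i'$ next. There are $O(\omega)$ exceptional edges. Hence, for all but $O(\omega)$ values of $i$, the clique $K_i'$ is regular, is attached at $b_i$, and introduces only good edges. At least $k-1$ of these lie in $A$ and do not have $K_i'$ as parent. By Observation~\ref{obs:good}, we obtain the twigs that were excluded.

For $(b)$, count the trees spanned by the paths from the root to a sequence of $\omega$ main cliques. Each new path starts at one of $O(\omega L_0)$ edges and has length at most $L_0$. So the expected number of such trees, with their sequences, is at most $n^2(C\omega L_0^2)^\omega$. A clean tree with $Z$ main cliques provides $Z^\omega$ of them, and Markov's inequality applies.

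For $(c)$, condition on $G'$, and fix such moves from $f$, with cliques $K_i$. It is very likely that at most $\omega$ of the $K_i$ have an edge other than $f$ which is a seed or lies in $G_0$, and that the event in~\eqref{eq:twigs} fails for the sets $K_i - f$. If none of the moves is vacant, then each of the remaining $K_i$ has an edge $b_i \ne f$ in another clique $K_i'$ which is dense in $A \cup K_i$. (If $K_i - f$ meets $A$, take the parent of its first infected edge.) Apply Lemma~\ref{lem:union} to the patterns $\{K_i,K_i'\}$, in which the side edges of $K_i$ are ghost and $f$ is free, unless they lie in $A$. Listing the $K_i$ and then the $K_i'$, we find the excluded twigs as before.

For $(d)$, take $2\omega^k$ such cliques and regard each as a pattern, with the uninfected edges inside $W$ free. By Lemma~\ref{lem:union}, all but $O(\omega)$ of them are regular, which forces $|W| = 2$, and introduce only good edges. We obtain $\omega^k$ twigs at $W$ with disjoint leaves, where an edge of $G'$ may now take the place of a witness tree. The expected number of such twigs is $O(\omega^{k-1})$, so this has probability at most $(C\omega^{k-1})^{\omega^k}/(\omega^k)! \le e^{-\omega}$.
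\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Assume the very likely conclusions of Lemmas~\ref{lem:pattern} and~\ref{lem:quiet}, and consider the first time at which a cluster $\cC$ has more than $L_1$ cliques. A step merges at most $k$ clusters, so this time is tame.

A \emph{source} is an input of a clique of $\cC$ which is a head or was infected as a seed. A \emph{forward path} from a source $g$ is a sequence of late cliques such that $g$ is an input of the first, and the output of each but the last is an input of the next and is not a head. Let $\cC_g$ be the union of these paths. Every late clique has a late input, so the sets $\cC_g$ cover $\cC$.

\medskip
\noindent\textbf{Claim 1:} $|\cC_g| = O(\omega^2L_0^2)$.

\begin{proof}[Proof of Claim 1]
Apply Lemma~\ref{lem:union} to the forward paths from $g$. List the diagram of $\cC_g$ from the root $g$, beginning with the cliques of $\cC_g$ in order of use. All but $O(\omega)$ of these are regular, and introduce only good inputs. By Observation~\ref{obs:good}, they are the main cliques of $O(\omega)$ clean trees.

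By rule~1 of the Seeded Process, the $\ell$ plain cliques in Lemma~\ref{lem:quiet}$(a)$ were used in consecutive quiet steps, so one of their outputs is a head. Hence our clean trees have depth at most $L_0$, and Lemma~\ref{lem:quiet}$(b)$ applies.
\end{proof}

\noindent\textbf{Claim 2:} There are at most $2\omega$ sources.

\begin{proof}[Proof of Claim 2]
Choose sources one at a time, starting with one source and a clique of $\cC$ having it as an input. Since $\cC$ is a cluster, each new source can be joined to an earlier one by two forward paths whose last cliques are equal or joined. After $j$ sources we have a pattern with at most $2j$ sinks, connected by the joins which define clusters.

Let $j'$ be the number of chosen sources which are not leaves of its diagram. Each is a head whose parent is in the pattern. List the pattern along the joins. For each such head, the later of its parent and the first clique having it as an input is irregular. So $j' \le (k+1)d$, where $d$ is the defect.

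Only the last clique of a forward path can be the parent of a head, so $j'$ increases by at most $3$ with each new source. Inductively, then, there are $h \ge j - (k+1)d_0 - 3$ late leaves, so $2j \le s_0(h+1)$, and Lemma~\ref{lem:pattern} gives $d \le d_0$ and $h < \omega$. Hence $j \le 2\omega$.
\end{proof}

Thus $|\cC| = O(\omega^3L_0^2) < L_1$. This contradiction proves $(a)$, and shows that all times are tame. By Markov's inequality, with probability $1 - O(n^{r-4k})$ the graph $A$ is such that parts $(c)$ and $(d)$ of Lemma~\ref{lem:quiet} hold with probability at least $1 - n^{-r}$ over $G'$. Fix such an $A$.

The expected number of moves from $f$ with side edges in $G'$ is $\Theta(\omega^{k-1})$. By~\eqref{eq:bal}, the expected number of pairs of them which meet outside $f$ is $o(1)$. By Chebyshev's inequality, the hypothesis of Lemma~\ref{lem:quiet}$(c)$ therefore holds at $f$ with high probability. So the expected number of vacant moves with side edges in $G'$ is at least $1/2$, which gives $(b)$.

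Finally, apply Lemma~\ref{lem:quiet}$(d)$ to the sets of at most $r$ vertices of $X$. The expected number of copies of $K_r^-$ in $A \cup G' \cup X$ containing an edge of $X$ is $O(\omega^{r+k})$. Hence $\sum_{S \in \cN(A,X)} (\omega p_*)^{|S|} = O(\omega^{r+k})$. Each $S$ is non-empty, so the sum in $(c)$ is $O(\eta\omega^{r+k}) = o(1)$.
\end{proof}

\section{The position of the threshold}\label{sec:super}

In this section we show that a process which survives for $M$ steps is about to percolate, and deduce Theorem~\ref{thm:pc}. Put $\Lambda(t) = |\< G_0 \cup U_t \>| - |A_0|$, and define
$$\tau_j := \min\{ t : \Lambda(t) \ge j \}, \qquad \tau := \min\{ t : G_0 \cup U_t \text{ percolates} \}.$$

\begin{prop}\label{prop:super}
For some $p_0$ with $(1 - C\eps)p_* \le p_0 \le (1-\eps)p_*$, with high probability
$$\tau_{2M} \le 3M \qquad \text{and} \qquad \tau_{2M} \le \tau \le \tau_M + \sqrt n.$$
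\end{prop}

Given a graph $A$, define a multigraph $\Gamma(A)$ whose vertices are the edges of $K_n$. Two edges are joined by one \emph{bond} for each clique which contains them both and has its other $k-1$ edges in $A$. Once $A$ is infected, infecting one member of a component of $\Gamma(A)$ infects them all. We shall show that the late edges create many cycles in this multigraph, and that many cycles force a very large component. We first need large components in $\Gamma(A_0)$. Let $Z_s(G)$ be the union of the components of $\Gamma(\<G\>)$ of order at least $s$.

\begin{lemma}\label{lem:susc}
For some $p_0$ in the range above, with high probability there is an $s \le \omega^{O(1)}$ such that $s|Z_s(G_0)| \ge c\,\eps^{-1/2}n^2/\log n$.
\end{lemma}

\begin{proof}
Call a witness tree \emph{small} if it has at most $m$ vertices. Let $\psi(p) \le q(p)$ be the probability that a given edge $e$ has a small witness tree with leaves in $G_{n,p}$. Take first $p = p_1 = (1-\eps)p_*$. Let $X$ be the indicator of $e \in G_{n,p}$, plus the number of cliques $K \supset e$ in which each edge $g \ne e$ has such a tree meeting $K$ only in $g$. By symmetry and Harris's inequality,
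$$\Ex X \ge p_1 + \big(1 - O(m/n)\big)\nu\psi(p_1)^k.$$

Given a clique $K$ counted by $X$, concatenate its $k$ trees and $K$. If the result has excess zero then it is a witness tree for $e$, and very likely a small one, by Lemma~\ref{lem:early}$(a)$. If $X \ge 2$, then we obtain in the same way a cascade in which some clique has no output, and which therefore has positive excess. By Lemma~\ref{lem:count} and symmetry, cascades of positive excess arise in these ways with probability at most $n^{-c}p_*$. Also, it is very likely that $X \le 2\omega^k + 1$, by Lemma~\ref{lem:quiet}$(d)$. Hence $\Ex X \le \psi(p_1) + n^{-c/2}p_*$, and so
$$\psi(p_1) - \nu\psi(p_1)^k \ge (1 - 2\eps)p_*.$$

On $[0,q_*]$ we have $p_* - (q - \nu q^k) = \Theta\big( p_*(1 - q/q_*)^2 \big)$. Thus $\psi(p_1) \ge (1 - C'\sqrt\eps)q_*$ for a constant $C'$, while $\psi\big( (1 - C\eps)p_* \big) \le (1 - 2C'\sqrt\eps)q_*$ if $C$ is large. We may therefore choose $p_0$ with $\psi'(p_0) \ge c\eps^{-1/2}$.

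Let $z(e)$ be the number of edges $f$ such that some small witness tree for $e$ has $f$ as a leaf and its other leaves in $G_0$. By Russo's formula, $\Ex z(e) \ge c\eps^{-1/2}$. Each such $f$ lies in the component of $e$ in $\Gamma(A_0)$. Reversing the outputs on the path from $f$ to $e$ gives an $\{e\}$-witness, so $z(e) \le \omega^{O(1)}$ for all $e$ on the event of Lemma~\ref{lem:early}.

By the BK inequality, only pairs of trees with a common edge contribute to the variance of $\sum_e z(e)$. Applying Lemma~\ref{lem:count} to their concatenation, with two special leaves, bounds this variance by $\omega^{O(1)}n^2/p_* = o(n^4)$. Hence, with high probability,
$$\sum_{s \le \omega^{O(1)}} |Z_s(G_0)| \ge \sum_e z(e) \ge c\,\eps^{-1/2}n^2,$$
and the lemma follows.
\end{proof}

Fix this $p_0$ from now on, and put $c_1 = 1/(10r^2)$. By the inequalities of Chernoff and Janson, with~\eqref{eq:bal} and $1/\lambda \le 3/8$, the graph $G_0$ has the following properties with high probability.
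\begin{itemize}
\item[(P1)] Every set $S$ of at least $n^{0.9}$ vertices spans at least $p_0|S|^2/4$ edges, and all but $\sqrt n$ of the other vertices have at least $r$ neighbours in $S$. All degrees exceed $2\sqrt n$.
\item[(P2)] Every set of at least $n^{1-rc_1}$ vertices contains a copy of $K_{r-2}$.
\item[(P3)] After any two vertices are deleted, the common neighbourhood of any three others contains at least $cn^{r-5}p_0^{\binom{r-2}{2}-3}$ copies of $K_{r-5}$.
\end{itemize}

Run the Seeded Process with $t = 3M$ and $B = \emptyset$. With high probability $|A_0| = o(n^2)$, so $U_{3M}$ has at least $2M$ edges outside $A_0$, and $\tau_{2M} \le \min\{3M,\tau\}$. Let $A$ be the infected graph after $M$ steps, and call a bond of $\Gamma(A)$ \emph{late} if it is not a bond of $\Gamma(A_0)$.

\begin{lemma}\label{lem:cycles}
With high probability, $\Gamma(A)$ has $n^2/\omega^{O(1)}$ vertex-disjoint cycles, each of length $\omega^{O(1)}$ and with $O(\log n)$ late bonds.
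\end{lemma}

\begin{proof}
Take $s$ from Lemma~\ref{lem:susc}, and write $Z = Z_s(G_0)$ and $|Z| = \beta n^2$, so $\beta \ge \omega^{-O(1)}$. By Lemma~\ref{lem:early}, membership of an edge in $Z$ is certified by a subgraph of $G_0$ on $\omega^{O(1)}$ vertices. Only $\omega^{O(1)}$ vertices can lie in a quarter of these certificates. So at least $M/2$ late edges $uv$ satisfy $|Z'| \ge |Z|/2$, where $Z' = Z_s(G_0 - u - v) \subset Z$.

Consider the $(r-2)$-tuples $(x,y,z,\dots)$ of distinct vertices of $G_0 - u - v$ with $xy,xz \in Z'$ and all other pairs in $G_0$. Apply (P1) to the $Z'$-neighbourhood of each $x$, and then (P3). By convexity, there are at least $c\beta^2n^{r-2}p_0^{\binom{r-2}{2}-2}$ such tuples.

For fixed $u$ and $v$, their common neighbourhood is a random set of density $p_0^2$, independent of $G_0 - u - v$. The expected number of tuples inside it is at least $c\beta^2/p_*$. To bound $\overline\Delta$ in Janson's inequality, drop the conditions on $xy$ and $xz$, and use the whole of $G_0$. By~\eqref{eq:bal}, the resulting quantity has expectation
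$$O\Big( p_*^{-1} + p_*^{-2}\sum_{i=3}^{r-1} n^{2-i}p_*^{1-\binom i2} \Big) \le n^{-c}p_*^{-2}.$$
So with high probability $\overline\Delta \le n^{-c/2}p_*^{-2}$ for all $u$, $v$ and $s$, and Janson's inequality allows a union bound over these choices. Each of our $M/2$ late edges therefore creates at least $c\beta^2/p_*$ late bonds inside $Z$. This gives at least $c\zeta\beta^2n^2$ late bonds in all.

By Lemma~\ref{lem:quiet}$(d)$, the degrees in $\Gamma(A)$ are $O(\omega^k)$. So $Z$ can be partitioned into sets which are connected in $\Gamma(A_0)$ and have between $s$ and $\omega^{O(1)}$ members. Contract these sets. There are at most $\beta n^2/s$ of them, and the ratio of late bonds to sets is at least $c\zeta\beta s \to \infty$.

A multigraph of order at most $n^2$ and average degree at least $4$ has a cycle of length $O(\log n)$, possibly a loop. Such a cycle lifts to $\Gamma(A)$, and deleting the sets on it removes $\omega^{O(1)}$ late bonds. Repeat this until half of the late bonds are gone.
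\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
Take the cycles of Lemma~\ref{lem:cycles}, and discard the at most $|A| \le n^{2-c}$ which visit an edge of $A$. The cliques of each remaining cycle form a pattern with one free edge, no sink and positive defect. By Lemma~\ref{lem:pattern}, we may also discard the cycles of length at most $L_1^{2r}$.

The diagram of a longer cycle has $\omega^{O(1)}$ vertices and, by Proposition~\ref{prop:local}$(a)$, at most $\omega L_1$ late leaves. Apply Lemma~\ref{lem:count} with all cliques in the top, giving up a factor of $p_*$ for each late leaf and for the free edge. This shows that, with high probability, all these diagrams have excess at most $3\omega L_1$, and hence defect $O((\omega L_1)^r)$.

List such a diagram with the cliques of the cycle first, in order. All but $O((\omega L_1)^r)$ of them are regular, and introduce only good inputs. So $L_0$ consecutive ones are the main cliques of a clean path, and their side edges lie in no other clique of the cycle. By Lemma~\ref{lem:quiet}$(a)$, the cycle contains a move $(K,e)$ from an edge $f$, with set $S$ of side edges, such that
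\begin{itemize}
\item[$(*)$] $S \subset H$, no edge of $S$ is a seed or lies in a dense clique, and $e$ and $f$ lie in the same component of $\Gamma(A \setminus S)$.
\end{itemize}
Thus, with high probability, $n^2/\omega^{O(1)}$ triples $(K,e,f)$ satisfy $(*)$.

Let $\cE$ be the event that every component of $\Gamma(A)$ has order at most $n^{2-c_1}$. Given an outcome in $\cE$ and a triple satisfying $(*)$, delete $S$ from $G_0$. By Observation~\ref{obs:delete} this replaces $A$ by $A \setminus S$. We obtain an outcome in $\cE$ in which $(e,f)$ is one of at most $n^{4-c_1}$ connected pairs. So the expected number of triples satisfying $(*)$, counted only on $\cE$, is at most
$$n^{4-c_1} n^{r-4} (2\rho)^{k-1} \le n^{2-c_1}.$$
It follows that $\Pr(\cE) \to 0$.

The graph $A$ is determined once $\tau_M$ seeds have been examined. With high probability one of the next $\sqrt n$ random edges lies in the largest component of $\Gamma(A)$, and then the closure has at least $n^{2-c_1}$ edges. By convexity it has $r-2$ vertices with a set $W$ of at least $n^{1-rc_1}$ common neighbours. By (P2), all edges among these $r-2$ vertices are infected, and hence so are all edges inside $W$. A vertex with $r-2$ neighbours in a complete infected graph becomes joined to all of it, so (P1) implies percolation.
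\end{proof}

If $t$ is an independent Poisson variable of mean $\mu$, then $G_0 \cup U_t$ has the law of $G_{n,p(\mu)}$, where
\begin{equation}\label{eq:poisson}
1 - p(\mu) = (1 - p_0)\, e^{-\mu/\binom n2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
Take $\omega = \lfloor n^{c_0} \rfloor$. By Proposition~\ref{prop:super}, with high probability $1 \le \tau \le 4M$. Hence $p_0 \le p_c \le p(5M)$, and so $p_c = (1 + O(\zeta))p_*$.
\end{proof}

\section{The width of the window}\label{sec:conc}

In this section we prove Theorem~\ref{thm:window}, by showing that an average of the times $\tau_j$ is concentrated. Define
$$\phi_t := \frac1M \, \big| \big\{ (j,t') : M < j \le 2M, \ t \le t' < 3M, \ \Lambda(t') < j \big\} \big|.$$
This is a function of $G_0$ and $u_1,u_2,\dots$, with values in $[0,3M]$. Note that $\phi_0$ is the average of $\min\{\tau_j,3M\}$ over $M < j \le 2M$.

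\begin{prop}\label{prop:conc}
With high probability, $|\phi_0 - \Ex\phi_0| \le \omega^{O(1)}\sqrt N$.
\end{prop}

We shall reveal only as much as is needed to run the process. The hidden edges which have so far had no effect then remain available for resampling.

\begin{explore}
First ask, for each edge in turn, whether it lies in $G_0 \setminus H$. Then run the Seeded Process with seeds $u_1,\dots,u_{3M}$, starting from $G_0$, and let $R$ denote the set of edges known so far to be infected.
\begin{enumerate}
\item[1.] Before each infection ask, for each copy $Q$ of $K_r^-$ in turn, whether $Q \setminus R \subset H$. If so, add $Q$ to $R$.
\item[2.] When a seed is examined, reveal it and, if it is not in $R$, ask whether it lies in $H$.
\end{enumerate}
\end{explore}

The answers determine the available cliques, and hence the run of the process and the value of $\phi_0$. A \emph{state} $\sigma$ is the event that the Exploration begins in a specified way. If $t$ seeds have been revealed in $\sigma$, then $\phi_0 - \phi_t$ is constant on $\sigma$.

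Call an outcome \emph{bad} if Lemma~\ref{lem:early}$(c)$ fails, or if the conclusion of Proposition~\ref{prop:local} fails for some $t \le 3M$ and $B$. This has probability $O(n^{2k+2+r-4k}) \le n^{-5}$. Call $\sigma$ \emph{typical} if $\Pr(\text{bad} \mid \sigma) \le n^{-3}$. By Doob's maximal inequality, with high probability the Exploration visits only typical states.

Put $\Lambda^B(t) = |\< G_0 \cup U_t \cup B \>| - |A_0|$, and define $\phi_t^B \le \phi_t$ by using $\Lambda^B$ in place of $\Lambda$. The next lemma is the main step of the proof.

\begin{lemma}\label{lem:key}
There is a $D = \omega^{O(1)}$ with the following property. If $\sigma$ is a typical state in which $t$ seeds have been revealed, and $|B| \le k$, then
$$\Ex\big[ \phi_t - \phi_t^B \,\big|\, \sigma \big] \le D \qquad \text{and} \qquad \Ex\big[ \, |\phi_t(G_0 \cup B) - \phi_t(G_0)| \,\big|\, \sigma \big] \le D.$$
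\end{lemma}

\begin{proof}
Fix $t \le t' < 3M$, and run the Seeded Process with seeds $u_1,\dots,u_{t'}$ followed by $B$. We \emph{taint} certain edges as it runs. An edge of $B$ is tainted if it is infected as one of these final seeds. When a clique with a tainted input is used, its output is tainted, unless it is a head. In that case we call the step an \emph{exit}, and taint its side edges instead.

The used cliques with a tainted input lie in at most $k$ clusters. So, unless the outcome is bad, there are at most $I = kL_1$ exits and at most $J = 2kI$ tainted edges.

For $i = 1,\dots,I$ in turn, we resample the $i$th exit, if there is one. Suppose that it is a move from $f$ with set $S$ of side edges. Call a move from $f$, with set $S'$ of side edges, \emph{admissible} if $S'$ is disjoint from $G_0 \setminus S$, and the move is the $i$th exit when $S$ is replaced by $S'$ in $H$ and $G_0$. Make this replacement for a uniformly random admissible move.

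By Observation~\ref{obs:delete}, the outcomes obtainable in this way have the same history up to the infection of $f$. They form an equivalence class, and they are equally likely. They also have the same value of $|A_0|$, and the same first $i-1$ exits. The questions asked in $\sigma$ concern only $G_0 \setminus H$, seeds examined before $B$, and cliques which are dense before $B$ is examined. So their answers do not change, and the resampling preserves $\Pr(\,\cdot \mid \sigma)$.

Every vacant move from $f$ is admissible. Indeed, Observation~\ref{obs:delete} allows us to delete $S$ and then add $S'$. Once $f$ is infected, the new clique is the only available one containing $f$, and it is used in a quiet step.

We choose the move by rejection sampling. Take a new uniformly random edge $e'$ and, if it is disjoint from $f$, extend it to a uniformly random move $(K',e')$ from $f$. Repeat until the move is admissible. Unless the current outcome is bad, Proposition~\ref{prop:local}$(b)$ shows that $\omega^{k+1}$ trials suffice with probability at least $1 - e^{-\omega/2}$. Draw the edges for the first $\omega^{k+1}$ trials of all $I$ rounds in advance, and call this collection $U'$. It consists of $I' = I\omega^{k+1}$ uniformly random edges, independent of each other and of the original outcome.

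Except with conditional probability at most $(I+1)n^{-3} + Ie^{-\omega/2} \le n^{-2}$, none of the $I+1$ outcomes is bad and all the new heads lie in $U'$. Suppose that this is so. Let $\widetilde G_0$ be the last graph obtained, and let
$$A' = \< G_0 \cup U_{t'} \cup U' \>$$
be formed from the original graph $G_0$. Every edge of $\widetilde G_0 \setminus G_0$ is a side edge of an exit. Such an edge is not used before that exit, and is tainted afterwards. The head of each exit lies in $U'$. By induction on time, in the process for $\widetilde G_0$ every used clique without a tainted input lies in $A'$. Hence every infected edge which is never tainted lies in $A'$.

So if $|A'| - |A_0| < j - J$ for some $j \le 2M$, then this process makes fewer than $j$ steps, and reaches the closure of $\widetilde G_0 \cup U_{t'} \cup B$. Since $\sigma$ says nothing about the seeds after $u_{t'}$, we conclude that
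$$\Pr\big( \Lambda^B(t') < j \,\big|\, \sigma \big) \ge \Pr\big( \Lambda(t' + I') < j - J \,\big|\, \sigma \big) - n^{-2}.$$
Summing over $j$ and $t'$ gives $\Ex[\phi_t - \phi_t^B \mid \sigma] \le I' + 3J + 1$.

Finally, replacing $G_0$ by $G_0 \cup B$ replaces $\Lambda$ by $\Lambda^B - a$, where $a = |\< G_0 \cup B \> \setminus A_0|$. So $0 \le \phi_t(G_0 \cup B) - \phi_t^B \le 3a$. Since $a \le \omega^{O(1)}$ unless the outcome is bad, the second bound follows.
\end{proof}

Learning that some edges are hidden does more than add them to the graph, because the earlier negative answers then impose new conditions on the other hidden edges. We control this effect by a recursion of the kind used to prove correlation decay in the hard-core model; see~\cite{Wei}.

\begin{lemma}\label{lem:question}
Let $\sigma$ be a typical state in which $G_0 \setminus H$ is known. Let $S$ be a set of at most $k$ edges outside $R$, with $\Pr(S \subset H \mid \sigma) > 0$. Then
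$$\big| \Ex[\phi_0 \mid \sigma, \, S \subset H] - \Ex[\phi_0 \mid \sigma] \big| \le 3D.$$
\end{lemma}

\begin{proof}
We may replace $\phi_0$ by $\phi = \phi_t$, where $t$ seeds have been revealed. Given $\sigma$, the set $H \setminus R$ is a binomial random set of density at most $2\rho$, conditioned to contain no member of a family $\cF$ of sets of the form $Q \setminus R$. Write $\cN(X) = \cN(R,X)$. Some outcome in $\sigma$ is not bad, and its final infected graph contains $R$. Hence
\begin{equation}\label{eq:weak}
\sum_{S' \in \cN(X)} (2\rho)^{|S'|} \le 1/10 \qquad \text{whenever } |X| \le \omega.
\end{equation}

Say that an event $\cE \subset \sigma$ has \emph{level $i$} if it is obtained by forbidding $H \setminus R$ to contain also the members of some $\cF' \subset \cN(X)$, where $|X| \le ki$. Let $\delta_i$ be the maximum of
$$\big| \Ex[\phi \mid \cE, \, S \subset H] - \Ex[\phi \mid \cE] \big|$$
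over such $\cE$, and over all sets $S$ of at most $k$ edges outside $R$ for which it is defined. We claim that if $k(i+1) \le \omega$, then
$$\delta_i \le 2D + \delta_{i+1}/5.$$
Since $\delta_i \le 3M$ always, iterating this gives $\delta_0 \le 3D$, as required.

Let $\cE' \subset \cE$ be the event that $\cE$ still holds after $S$ is added to $H$. Then
$$\Ex[\phi \mid \cE, \, S \subset H] = \Ex[\phi(G_0 \cup S) \mid \cE'].$$
The event $\cE'$ is obtained from $\cE$ by forbidding the sets $F \setminus S$, where $F \in \cF \cup \cF'$ meets $S$. These are non-empty, and lie in $\cN(X \cup S)$. By Harris's inequality and~\eqref{eq:weak}, we have $\Pr(\cE' \mid \sigma) \ge 9/10$. So, by Lemma~\ref{lem:key}, the last expectation is within $2D$ of $\Ex[\phi \mid \cE']$.

Now pass from $\cE$ to $\cE'$ by forbidding one set $S'$ at a time. Each intermediate event has level $i+1$, and given this event $S' \subset H$ has probability $\alpha \le (2\rho)^{|S'|}$. Forbidding $S'$ therefore changes the expectation of $\phi$ by at most $\alpha\delta_{i+1}/(1-\alpha)$. By~\eqref{eq:weak}, the total change is at most $\delta_{i+1}/5$.
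\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Consider the martingale $\Ex[\phi_0 \mid \sigma]$ along the Exploration, stopped at the first state which is not typical. With high probability its final value is $\phi_0$.

Suppose that a question whose answer is not yet determined is answered positively with conditional probability $\alpha$. Then $\alpha \le 1/2$. A positive answer changes the martingale by at most $3D$, by Lemma~\ref{lem:key} for questions about $G_0 \setminus H$, and by Lemma~\ref{lem:question} for the others. So the increment has conditional variance at most $18\alpha D^2$. Each such positive answer reveals a new edge of $G_0$, so the expected sum of the $\alpha$ is at most $N$.

Suppose instead that $u_{t+1}$ is revealed in state $\sigma$, so that $\phi_0 - \phi_{t+1}$ is already determined. For every edge $b$, shifting the later seeds by one place gives
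$$\big| \Ex[\phi_{t+1} \mid \sigma, \, u_{t+1} = b] - \Ex[\phi_t^{\{b\}} \mid \sigma] \big| \le 1.$$
By Lemma~\ref{lem:key}, the increment is therefore at most $D + 2$ in absolute value. At most $3M$ seeds are revealed.

The final value of the martingale thus has variance $O(D^2N)$, and Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Take $\omega = \lceil (\log n)^2 \rceil$, and put $t_* = \Ex\phi_0 \le 3M$. By Proposition~\ref{prop:super}, with high probability
$$\tau_M \le \phi_0 \le \tau_{2M} \le \tau \le \tau_M + \sqrt n.$$
So, by Proposition~\ref{prop:conc}, with high probability $|\tau - t_*| \le y$, where $y = (\log n)^{C}\sqrt N$ and $C$ is large. By~\eqref{eq:poisson}, with high probability $G_{n,p(\mu)}$ percolates when $\mu = t_* + 2y$, and fails to percolate when $\mu = \max\{t_* - 2y, 0\}$. These two values of $p$ enclose $p_c$, and differ by
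$$O(y/n^2) = O\big( n^{-1-1/(2\lambda)}(\log n)^C \big).$$
After increasing $C$, this proves the first and last assertions.

For any event $\cE$, the Cauchy--Schwarz inequality gives
$$\Big| \frac{d}{dp}\Pr(G_{n,p} \in \cE) \Big| = \frac{|\mathrm{Cov}( \mathbf 1_\cE, |G_{n,p}| )|}{p(1-p)} \le \frac{n}{\sqrt{p(1-p)}}.$$
Near $p_c$ this is $O(n^{1+1/(2\lambda)})$, which proves the middle assertion.
\end{proof}

\section{Open problems}\label{sec:open}

We have not been able to remove the logarithmic factor from Theorem~\ref{thm:window}. For vertex bootstrap percolation on $G_{n,p}$, Janson, {\L}uczak, Turova and Vallier~\cite{JLTV} found a Gaussian window, and the analogy with their model suggests the following.

\begin{prob}
Let $r \ge 5$, and let $p = p_c + z\,n^{-1-1/(2\lambda)}$ with $z$ fixed. Does the probability of percolation converge to a normal distribution function of $z$?
\end{prob}

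The error term in Theorem~\ref{thm:pc} is much larger than the window. We expect cascades of small positive excess to move $p_c$ away from $p_*$ by far more than the width of the window.

\begin{prob}
Determine the second term in the expansion of $p_c(n,K_r)$ for $r \ge 5$.
\end{prob}

Finally, the resampling in Section~\ref{sec:conc} makes little use of the shape of $K_r$, whereas Lemma~\ref{lem:structure} depends on it.

\begin{prob}
For which graphs in place of $K_r$ does the window have width $n^{-1+o(1)}\sqrt{p_c}$?
\end{prob}

\end{document}
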